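\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{prop}[theo]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\theoremstyle{remark}
\newtheorem{rema}[theo]{Remark}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbf{C}}
\newcommand{\RR}{\mathbf{R}}
\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\tX}{\widetilde{X}}
\newcommand{\mA}{\mathcal{A}}
\newcommand{\mE}{\mathcal{E}}
\newcommand{\mF}{\mathcal{F}}
\newcommand{\mM}{\mathcal{M}}
\newcommand{\mR}{\mathcal{R}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\bc}{\mathbf{c}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Hol}{Hol}

\title[Optimal bounds on Wahl singularities]{Optimal symplectic bounds on Wahl singularities\\ from a Noether inequality}
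\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be a symplectic 4-manifold with $K=[\omega]$ and $b^+>1$ which contains a rational homology ball $B_{p,q}$ of length $\ell$. Evans and Smith proved that $\ell\leq 4K^2+7$, and the best bound in the literature is $4K^2+1$. We prove that $\ell\leq(40K^2+51)/11$, and that the slope $40/11$ is optimal. More precisely, we find the largest possible $\ell$ for every $K^2\neq 10$, and the largest possible $B_{p,1}$ for every $K^2$. The upper bounds apply to Wahl singularities of stable surfaces with $p_g>0$. They rest on a Noether inequality for symplectic 4-manifolds, proved using $U(2)$ monopoles. We also show that $p\leq 9$ if $B_{p,1}$ embeds symplectically in a quintic surface.
\end{abstract}

\maketitle

\section{Introduction}

Surfaces of general type degenerate to the stable surfaces of Koll\'ar and Shepherd-Barron \cite{KSB}. By a theorem of Alexeev \cite{Al}, the stable surfaces with given $K^2$ form a bounded family, and one would like to know how complicated their singularities can be. The basic case is that of the \emph{Wahl singularity} $\frac{1}{p^2}(pq-1,1)$. It is resolved by a chain of spheres $C_1,\ldots,C_\ell$ with $C_j^2=-b_j$, where
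\[\frac{p^2}{pq-1}=[b_1,\ldots,b_\ell]=b_1-\frac{1}{b_2-\frac{1}{b_3-\cdots}},\]
and $\ell$ is its \emph{length}.

\begin{theo}\label{theo:alg}
Let $W$ be a projective surface with ample canonical class, $p_g>0$, and only Du Val and Wahl singularities. Then each Wahl singularity of $W$ has length
\[\ell\leq\frac{40K_W^2+51}{11}.\]
\end{theo}

\begin{rema}
After work of Lee \cite{Lee}, Khodorovskiy \cite{Kh} and Rana \cite{Ra}, the bound $\ell\leq 4K^2+7$ was proved by Evans and Smith \cite{ES}. Rana and Urz\'ua \cite{RU} obtained $\ell\leq 4K^2+1$ for non-rational surfaces with one singularity, and gave examples of equality with $K^2=1$. Reyes and Urz\'ua \cite{ReU} observed that the argument of \cite{ES} can be adjusted to give $4K^2+1$ too; see also \cite{FRU}. Theorem \ref{theo:alg} improves on this for every $K^2\geq 11$.
\end{rema}

The Milnor fibre of the Wahl singularity is a symplectic rational homology ball $B_{p,q}$. Replacing the singularities of $W$ by their Milnor fibres gives a symplectic manifold with $K=[\omega]$, with $b^+=2p_g+1$, and with the same $K^2$ \cite[Remark 1.5]{ES}. Theorem \ref{theo:alg} therefore follows from the next result, which sharpens both inequalities of \cite[Theorem 1.4]{ES} under the same hypotheses. Put
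\[u_0=\max\left(0,\left\lceil\frac{2K^2-19}{11}\right\rceil\right).\]

\begin{theo}\label{theo:main}
Let $(X,\omega)$ be a closed symplectic 4-manifold with $K=[\omega]$ and $b^+>1$, in which $B_{p,q}$ embeds symplectically. Then
\begin{equation}\label{eq:main}
\ell\leq 4K^2+1-2u_0
\end{equation}
if $K^2\neq 10$, and $\ell\leq 41$ if $K^2=10$. If $q=1$, so that $\ell=p-1$, then
\begin{equation}\label{eq:mainspecial}
\ell\leq\min\left(2K^2+1,\left\lfloor\frac{20K^2+29}{11}\right\rfloor\right).
\end{equation}
\end{theo}

\begin{theo}\label{theo:sharp}
For every value of $K^2\geq 1$, each of \eqref{eq:main} and \eqref{eq:mainspecial} is an equality for some ball in some simply connected $X$ with $K=[\omega]$ and $b^+>1$.
\end{theo}

\begin{rema}
One value is left open: for $K^2=10$ we only know that the greatest length is $39$, $40$ or $41$. Our examples are symplectic, and we do not claim that Theorem \ref{theo:alg} is optimal for algebraic surfaces. We do not treat $b^+=1$.
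\end{rema}

Kronheimer asked which $B_{p,1}$ embed in the quintic surface. For symplectic embeddings it was shown in \cite{ES} that $p\leq 12$.

\begin{coro}\label{coro:quintic}
If $B_{p,1}$ embeds symplectically in a manifold with $K=[\omega]$ which is homeomorphic to the quintic surface, then $p\leq 9$. Some such manifold contains $B_{9,1}$.
\end{coro}

\begin{rema}
The slope drops below $4$ for the following reason. Let $S$ be the minimal model of the rational blow-up of $X$. If $\ell$ is close to $4K^2$, then $S$ has a small canonical class and contains a long chain of $-2$-spheres. For a complex surface this would contradict Noether's inequality. But $S$ need not be complex, even when $X$ is, so we prove a symplectic substitute (Theorem \ref{theo:noether}).

Inequalities of this kind were conjectured by Fintushel and Stern (see \cite{FPS}) and by Mari\~no, Moore and Peradze \cite{MMP}. For $K=0$ they are due to Morgan and Szab\'o, Bauer, and Li \cite{MS,Ba,Li}. The idea of deriving them from the monopole cobordism of Pidstrigach and Tyurin \cite{PT} belongs to Feehan, Kronheimer, Leness and Mrowka \cite{FKLM}. That paper and its sequel \cite{FL2} take $b_1=0$ and assume a hypothesis about reducible solutions in the lower Uhlenbeck strata. We need neither assumption. We remove the unwanted reducibles by extending Taubes's perturbation to the non-abelian equations.
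\end{rema}

\subsection{Structure of the paper}

Section \ref{sct:noether} states the Noether inequality and converts it into a bound on $b^-$ (Corollary \ref{coro:bminus}). Section \ref{sct:monopoles} contains its proof, and is not needed for reading what follows. Section \ref{sct:basics} describes Wahl chains and the minimal model $S$. Sections \ref{sct:towards}--\ref{sct:bounding} prove \eqref{eq:main}, starting from the count of good and bad exceptional classes used in \cite{Ra,RU,ES}. Section \ref{sct:special} treats $q=1$, and Section \ref{sct:examples} constructs the examples.

\section{Canonical curves and a Noether inequality}\label{sct:noether}

We identify $H_2$ with $H^2$ and, except where we choose a bundle, work modulo torsion. In this section and the next, $(S,\omega)$ is a closed connected symplectic 4-manifold with $b^+>1$, $J$ is a compatible almost complex structure, $g_J$ is the associated metric, and $K$ is the canonical class. We write $\chi=\frac12(1-b_1+b^+)$, so that
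\begin{equation}\label{eq:bminus}
b^-=b^++8\chi-K^2.
\end{equation}

\subsection{Special classes}

A class is \emph{effective} if it is a sum, possibly empty, of classes of $J$-holomorphic curves. We label a spin$^c$ structure by the line bundle $L$ by which it differs from the canonical one.

\begin{theo}[Taubes \cite{T1,T2,T3}]\label{theo:taubes}
\leavevmode
\begin{enumerate}
\item If $a$ or $K-a$ is not effective, then for the metric $g_J$ and a suitable perturbation the Seiberg--Witten equations have no solution on any $L$ with $c_1(L)=a$.
\item The trivial bundle has Seiberg--Witten invariant $\pm1$, and all other torsion bundles have invariant $0$.
\end{enumerate}
\end{theo}

Part (1) is \cite[Theorem 1.3]{T3} combined with charge conjugation. The theorem shows that $K$ is effective. An irreducible curve $D$ with $K\cdot D<0$ therefore has $D^2<0$, and is an embedded $-1$-sphere by adjunction. We call $(S,J)$ \emph{minimal} if there is no such curve. In that case $K^2\geq 0$.

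\begin{defi}
A class $a$ is \emph{special} if $a$ and $K-a$ are effective and $a\cdot(K-a)\leq 0$.
\end{defi}

Thus $0$ and $K$ are special, and $K-a$ is special whenever $a$ is.

\begin{lemm}\label{lemm:special}
If $(S,J)$ is minimal and $a$ is special, then $a\cdot(K-a)=0$, and $0\leq a\cdot D\leq K\cdot D$ for every effective class $D$.
\end{lemm}
\begin{proof}
Write $K=\sum k_iD_i$ and $a=\sum x_ik_iD_i$, where the $D_i$ are distinct irreducible curves, $k_i>0$ and $0\leq x_i\leq 1$. Then
\[a\cdot(K-a)=\sum_i k_ix_i(1-x_i)\,K\cdot D_i+\sum_{i<j}k_ik_j(x_i-x_j)^2\,D_i\cdot D_j.\]
Every term is nonnegative, so every term vanishes. Hence $x_i=x_j$ whenever $D_i$ meets $D_j$, and $a\cdot D_i=x_iK\cdot D_i\geq 0$. Any other curve meets $a$ nonnegatively by positivity of intersections. The same argument applies to $K-a$.
\end{proof}

\subsection{The inequality}

\begin{theo}\label{theo:noether}
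Let $(S,J)$ be minimal, and let $w\in H^2(S;\ZZ)$ satisfy:
\begin{enumerate}
\item[(i)] $w\cdot(w+K)=-2\chi-2$;
\item[(ii)] $(w-K)\cdot a>0$ for every nonzero special class $a$;
\item[(iii)] $w$ is odd on some embedded sphere of square $-2$.
\end{enumerate}
Then $b^+\leq 2K\cdot w+3$.
\end{theo}

A short chain of $-2$-spheres is enough to produce such a class.

\begin{coro}\label{coro:bminus}
Let $(S,J)$ be minimal and contain a chain of seven $J$-holomorphic $-2$-spheres. Let $h$ be an integral class with $h^2>0$ which is orthogonal to these spheres and positive on all nonzero special classes. Put $u=K^2+K\cdot h$. Then
\[b^-\leq 10u+19-K^2.\]
If $\chi\geq 0$, then also $b^+\leq 2u+3$.
\end{coro}
\begin{proof}
For each $M\geq 1$, the lattice spanned by the chain contains a class $\Lambda$ of square $-2M$ which is odd on one of the spheres. In the standard model of $A_7$, this asks for a vector in $\ZZ^8$ with sum $0$, sum of squares $2M$, and entries of both parities. If $M$ is odd, write $M=\sum_{i=1}^4x_i^2$ and take $(x_1,-x_1,\ldots,x_4,-x_4)$. If $M$ is even, use Gauss's theorem on triangular numbers to write $M-2=\sum_{i=1}^4x_i(x_i+1)$, and take
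\[(x_1+1,-x_1,\,x_2+1,-x_2,\,x_3,-x_3-1,\,x_4,-x_4-1).\]

Since $K$ is special, $K\cdot h\geq 0$. Let $j\geq 1$ be the least integer for which the even number
\[Q(j)=(K+jh)\cdot(2K+jh)=2K^2+3jK\cdot h+j^2h^2\]
is at least $-2\chi$. Choose $\Lambda$ as above with $\Lambda^2=-2\chi-2-Q(j)$. Special classes are orthogonal to $\Lambda$ by Lemma \ref{lemm:special}, so $w=K+jh+\Lambda$ satisfies (i)--(iii). Therefore
\[b^+\leq 2u+3+2(j-1)K\cdot h.\]
If $\chi\geq 0$, then $j=1$. So $b^+\leq 2u+3$ and $\chi\leq u+2$, and \eqref{eq:bminus} gives the claim. If $\chi<0$, the choice of $j$ gives $3(j-1)K\cdot h\leq-2\chi$, and \eqref{eq:bminus} gives the stronger bound $b^-\leq 2u+3-K^2$.
\end{proof}

\section{Non-abelian monopoles}\label{sct:monopoles}

We prove Theorem \ref{theo:noether}. Assuming that $b^+>2K\cdot w+3$, we will construct a compact 1-manifold with an odd number of boundary points.

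Let $W^\pm$ be the canonical spinor bundles, with a fixed spin$^c$ connection. For $k\geq 0$, let $V_k$ be the Hermitian rank 2 bundle with $c_1=w$ and $c_2=-k$. Fix a closed imaginary 2-form $\theta$ representing $-2\pi iw$, and let $\mA_k$ be the space of unitary $L^6_1$ connections on $V_k$ with $\tr F_A=\theta$. We divide by the group of \emph{all} unitary $L^6_2$ gauge transformations. A subscript $0$ on an endomorphism denotes its traceless part.

Fix disjoint embedded loops $\gamma_1,\ldots,\gamma_{b_1}$ which form a basis of $H_1(S;\ZZ)$ modulo torsion. The \emph{holonomy conditions} are
\begin{equation}\label{eq:hol}
\tr\Hol_{\gamma_i}(A)=0,\qquad i=1,\ldots,b_1.
\end{equation}
Each says that the holonomy of the associated $SO(3)$ connection is a half-turn, so each has real codimension one.

By (i), the anti-self-duality equation on $\mathfrak{su}(V_k)$ has index
\begin{equation}\label{eq:asdindex}
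-2w^2-6\chi-8k=2K\cdot w+4-2\chi-8k<b_1-8k,
\end{equation}
where the inequality is our assumption on $b^+$. The Dirac operator $D_A$ on $W^+\otimes V_k$ has complex index
\begin{equation}\label{eq:diracindex}
2\chi+\tfrac12w\cdot(w-K)+k=\chi-1-K\cdot w+k.
\end{equation}

\subsection{The choice of metric}

For a connection $B$ on a line bundle $L$ and a section $\Psi$ of $W^+\otimes L$, we write the Seiberg--Witten equations as
\begin{equation}\label{eq:sw}
2F_B^+-\theta^+=\tau(\Psi)+\eta,\qquad D_B\Psi=0.
\end{equation}
Here $\tau(\Psi)$ acts by Clifford multiplication as $(\Psi\otimes\Psi^*)_0$, and $\eta$ is an imaginary self-dual form. We call $a=c_1(L)$ the \emph{class} of a solution. The expected dimension is $a\cdot(a-K)$. Solutions with $\Psi=0$ occur only when $\eta$ lies in an affine subspace of codimension $b^+$, the \emph{wall} of $a$.

Let $\mF$ consist of $0$ and all classes $a$ with $a\cdot(w-a)\leq 0$ for which \eqref{eq:sw} has a solution with $\eta=0$, for some metric in a fixed small neighbourhood of $g_J$. This set is finite, because $(2a-w)^2\geq w^2$ and the usual estimates bound the self-dual part of $2a-w$.

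A nonzero special class has $a\cdot(w-a)=a\cdot(w-K)>0$, by Lemma \ref{lemm:special} and (ii). So no nonzero $a\in\mF$ is special. For each such $a$ there is therefore a perturbation for which \eqref{eq:sw} has no solutions of class $a$ with the metric $g_J$: either Theorem \ref{theo:taubes}(1) applies, or the expected dimension is negative. By compactness, the absence of solutions persists for nearby metrics and perturbations. We fix a nearby metric $g$ which is generic in the following sense.

\begin{lemm}\label{lemm:asd}
For generic $g$, the form $\eta=0$ lies on no wall, and no $A\in\mA_k$ with $(F_A^+)_0=0$ satisfies $b_1-k$ or more of the conditions \eqref{eq:hol}.
\end{lemm}
\begin{proof}
By (iii), $\mathfrak{su}(V_k)$ has no flat connection and $2a-w$ is never zero. A non-flat anti-self-dual $SO(3)$ connection which is reducible on an open set has holonomy in $O(2)$. Its curvature is then a nonzero integral anti-self-dual harmonic form with coefficients in a flat real line bundle $\lambda$. For generic $g$ there are no such forms, provided $b^+(S;\lambda)>0$; see \cite[\S4.3]{DK} and \cite[\S2(i)]{KM}. For trivial $\lambda$ this holds by assumption, which also gives the claim about walls. For nontrivial $\lambda$ the index theorem gives
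\[b^+(S;\lambda)=2\chi+b_1(S;\lambda)=K^2-8\chi+b^-(S;\lambda).\]
The first expression is positive if $\chi>0$. The second is positive if $\chi\leq 0$, since the sphere in (iii) shows that $b^-(S;\lambda)\geq 1$.

So we need only consider connections which are irreducible on every open set. For these, the Freed--Uhlenbeck theorem holds with any subset of the conditions \eqref{eq:hol} imposed. Indeed, take an element of the cokernel of the linearisation in $(g,A)$. Its 2-form component is $d_A$-coclosed away from the loops, and the local argument of \cite[\S4.3.4]{DK} shows that it vanishes there. The remaining components then vanish because the holonomies can be varied independently. Hence the cut-down moduli spaces are regular for generic $g$. By \eqref{eq:asdindex} they have negative dimension.
\end{proof}

Since $b^+>1$, we can choose a smooth path $\eta_t$, $t\in[0,1]$, which starts at $\eta_0=0$ and avoids the walls of all $a\in\mF$, together with times $t_a$ such that:
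\begin{itemize}
\item if $a\in\mF$ is nonzero, there are no solutions of class $a$ for $\eta=\eta_{t_a}$;
\item if $a=0$, the solutions of class $a$ for $\eta=\eta_{t_a}$ are regular.
\end{itemize}
In the second case the number of solutions is odd, by Theorem \ref{theo:taubes}(2). By compactness there is an $\epsilon>0$ such that $\|\Psi\|^2_{L^2}>\epsilon$ for all solutions along the path whose class is in $\mF$. Fix a smooth function $\beta\colon[0,\infty)\to[0,1]$ which is $0$ near $0$ and $1$ on $[\epsilon,\infty)$.

\subsection{The equations}

Consider pairs $(A,\Phi)$, where $A\in\mA_k$ and $\Phi$ is an $L^6_1$ section of $W^+\otimes V_k$. A pair with $\Phi\neq 0$ is \emph{reducible} if $\Phi$ takes values in $W^+\otimes L$ for a parallel line subbundle $L$. Otherwise it is \emph{irreducible}, and its stabiliser is trivial. We use these words only when $\Phi\neq 0$.

Let $G_A=(1+\nabla_A^*\nabla_A)^{-1}$, acting on sections of $V_k$ or of $\operatorname{End}V_k$, and let $G$ be the same operator on functions. Kato's inequality gives
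\begin{equation}\label{eq:kato}
|G_Af|\leq G|f|\leq\|f\|_{L^\infty}.
\end{equation}
Write $\Phi\Phi^*\in\operatorname{End}V_k$ for the trace of $\Phi\otimes\Phi^*$ over $W^+$. For $\Phi\neq 0$ define
\[\Pi(A,\Phi)=\frac{G_A(\Phi\Phi^*)}{G(|\Phi|^2)},\]
and let $\bc(A,\Phi)\in H^2(S;\RR)$ be the harmonic part of $\frac{i}{2\pi}\tr(F_A\Pi)$. The denominator of $\Pi$ is everywhere positive, and $|\Pi|\leq 1$. At a reducible pair, $\Pi$ is the orthogonal projection onto $L$, and so $\bc=c_1(L)$.

The term $\Pi$ will carry the perturbation $\eta_t$. We also need perturbations for transversality, in the role played by holonomy perturbations in \cite{FL1,Kr}. Fix countable dense sets, containing $0$, of smooth complex functions and of smooth sections of $(W^+)^*$, $W^-$ and $\Lambda^+$. A \emph{word} is a rule $(A,\Phi)\mapsto\phi\in\Gamma(V_k)$ of the following kind. Contract $\Phi/\sqrt{1+|\Phi|^2}$ with one of the chosen sections of $(W^+)^*$. Then apply finitely many operators, each of which is $G_A$ or multiplication by one of the chosen functions. Given words $\phi_1,\ldots,\phi_5$ and chosen sections $\zeta$ of $\Lambda^+$ and $\psi$ of $W^-$, form
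\begin{equation}\label{eq:basic}
\|\phi_1\wedge\phi_2\|_{L^2}^2\cdot\bigl(\zeta\otimes(\phi_3\phi_4^*)_{\mathfrak{su}},\ \psi\otimes\phi_5\bigr),
\end{equation}
where the subscript denotes projection to $\mathfrak{su}(V_k)$.

There are countably many expressions \eqref{eq:basic}. Each is defined for all $k$, and is a smooth gauge-equivariant map to $L^6_1$ whose derivatives are bounded on bounded sets. By \eqref{eq:kato}, each is bounded in $L^\infty$ independently of $(A,\Phi)$. Their real linear combinations with sufficiently rapidly decreasing coefficients form a separable Banach space of perturbations $P=(P',P'')$ with the same properties. Every $P$ vanishes on reducible pairs and when $\Phi=0$.

For $t\in[0,1]$, our equations are
\begin{equation}\label{eq:monopole}
\begin{aligned}
(F_A^+)_0&=\tau(\Phi)+\eta_{t\beta(\|\Phi\|^2_{L^2})}\otimes\Pi_0(A,\Phi)+P'(A,\Phi),\\
D_A\Phi&=P''(A,\Phi).
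\end{aligned}
\end{equation}
Here $\tau(\Phi)$ corresponds to the part of $\Phi\otimes\Phi^*$ which is traceless in both factors. The term involving $\Pi$ is zero when $\Phi$ is small. The added terms have compact derivative as maps to $L^6$, so the problem is Fredholm. The central part of the connection contributes $b_1-1$ to the index. By \eqref{eq:asdindex} and \eqref{eq:diracindex}, the index of \eqref{eq:monopole} together with \eqref{eq:hol}, at fixed $t$, is
\begin{equation}\label{eq:index}
1-6k.
\end{equation}

Consider a reducible pair, with $A=B\oplus B'$ on $V_k=L\oplus L'$ and $a=c_1(L)$. Then $a\cdot(w-a)=-k$, and \eqref{eq:monopole} becomes \eqref{eq:sw} with $\eta=\eta_{t\beta}$. So at $t=0$ we have $a\in\mF$. At any $t$, if $a\in\mF$ then $\beta=1$ near the solution, by the choice of $\epsilon$. Setting $t_a=0$ for $a\notin\mF$, we conclude:
\begin{equation}\label{eq:empty}
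\text{for each $a\neq 0$, there is no reducible solution of class $a$ at time $t_a$.}
\end{equation}

\subsection{Transversality and compactness}

\begin{lemm}\label{lemm:trans}
For generic $P$, the irreducible solutions of \eqref{eq:monopole} and of any subset of \eqref{eq:hol} are cut out transversely, on every $V_k$. This holds both with $t$ varying and at each of the times $0$, $1$, $t_a$.
\end{lemm}
\begin{proof}
Let $(A,\Phi)$ be irreducible, and let $\pi$ be the orthogonal projection of $L^2(V_k)$ onto the closed span of the words at $(A,\Phi)$. This span is preserved by $G_A$ and by multiplication by smooth functions. That family of operators is closed under adjoints, so $\pi$ commutes with all of them. Because it commutes with functions, $\pi$ is a measurable bundle endomorphism. Because it commutes with $G_A$, it preserves $L^2_2$ and commutes with $\nabla_A^*\nabla_A$. It then commutes with
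\[[\nabla_A^*\nabla_A,f]=\Delta f-2\nabla_{A,\operatorname{grad}f}\]
for every $f$, so it is parallel. Its image contains the components of $\Phi$, so $\pi=1$.

Hence the words span the fibre of $V_k$ at almost every point. An $L^{6/5}$ section which annihilates all the expressions \eqref{eq:basic} is therefore zero. As the holonomies can be varied independently, the linearisation in $(A,\Phi,P)$ is onto. Now apply the Sard--Smale theorem.
\end{proof}

\begin{lemm}\label{lemm:compact}
Let $(t_n,A_n,\Phi_n)$ be solutions of \eqref{eq:monopole} on $V_0$. After passing to a subsequence and applying bundle isomorphisms, they converge in $L^6_{1,\mathrm{loc}}$, outside a set of at most $k$ points, to a solution $(t,A,\Phi)$ on $V_k$, for some $k\geq 0$. If $\Phi\neq 0$, then $\bc(A_n,\Phi_n)\to\bc(A,\Phi)$.
\end{lemm}
\begin{proof}
The added terms in \eqref{eq:monopole} are uniformly bounded, and $\langle\tau(\Phi)\Phi,\Phi\rangle\geq\frac14|\Phi|^4$. The Weitzenb\"ock formula therefore gives, in the weak sense,
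\[(1+\Delta)|\Phi_n|^2\leq c+d^*\mu_n,\qquad|\mu_n|\leq c|\Phi_n|.\]
Here $c$ is independent of $n$, and the 1-form $\mu_n$ comes from integrating $\langle D_{A_n}^*P'',\Phi_n\rangle$ by parts. The kernel of $G$ is positive and has integrable gradient, so $\|\Phi_n\|_{L^\infty}^2\leq c'(1+\|\Phi_n\|_{L^\infty})$. Thus $\Phi_n$ and $F_{A_n}^+$ are bounded in $L^\infty$, and $F_{A_n}$ is bounded in $L^2$ by Chern--Weil theory. The determinant connections lie in a compact torus modulo gauge.

We can now apply Uhlenbeck's compactness and removable singularity theorems for connections with bounded $F^+$, as in \cite[\S3(ii)]{Kr}. A subsequence of $A_n$ converges weakly in $L^6_{1,\mathrm{loc}}$, outside at most $k$ points, to some $A\in\mA_k$. By the Dirac equation we may assume that $\Phi_n$ converges in the same sense to a bounded section $\Phi$. In particular both converge in $C^0_{\mathrm{loc}}$.

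Suppose that sections $f_n$ are uniformly bounded and converge in $C^0_{\mathrm{loc}}$ to $f$. Then $G_{A_n}f_n$ is bounded in $L^\infty$ and in $L^6_{2,\mathrm{loc}}$, and its covariant derivative is bounded in $L^2$. Any subsequential limit $f'$ is thus a bounded section of finite energy, with $(1+\nabla_A^*\nabla_A)f'=f$ outside a finite set. Points have zero capacity, so $f'=G_Af$. Hence $G_{A_n}f_n\to G_Af$ in $C^0_{\mathrm{loc}}$.

By induction, every word converges boundedly and in $C^0_{\mathrm{loc}}$ to its value at $(A,\Phi)$. The same holds for $\Pi$ if $\Phi\neq 0$. The $L^2$ norms in \eqref{eq:basic} and \eqref{eq:monopole} converge by dominated convergence. So the right-hand sides of \eqref{eq:monopole} converge in $C^0_{\mathrm{loc}}$, and the limit solves \eqref{eq:monopole} outside the finite set. Since $\Phi$ is bounded, the Dirac equation holds weakly on all of $S$, and $\Phi\in L^6_1$. Elliptic estimates in Coulomb gauge now give strong convergence in $L^6_{1,\mathrm{loc}}$. Finally, the $L^2$ bound shows that $F_{A_n}$ has uniformly small $L^1$ norm near the finite set, so $\bc$ converges.
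\end{proof}

\subsection{Counting ends}

\begin{proof}[Proof of Theorem \ref{theo:noether}]
Fix a generic $P$. Let $\mM$ be the moduli space of irreducible solutions $(t,A,\Phi)$ of \eqref{eq:monopole} and \eqref{eq:hol} on $V_0$, and let $\mM_t$ be its slice at time $t$. By \eqref{eq:index}, $\mM$ is a surface with boundary $\mM_0\cup\mM_1$.

A limit on $V_k$ of a sequence in $\mM$ satisfies at least $b_1-k$ of the holonomy conditions, because the loops are disjoint. It has $\Phi\neq 0$, by Lemma \ref{lemm:asd}. If it is irreducible, it lies in a regular moduli space of dimension at most $2-6k+k$, so $k=0$. Thus every sequence in $\mM$ has a subsequence which either converges in $\mM$ or converges to a reducible solution. In the second case $\bc$ tends to the class of that solution.

Choose $\varrho>0$ so that the closed balls of radius $\varrho$ about the integral points $a\in H^2(S;\RR)$ are disjoint. We also require $\varrho$ to be a regular value of every function $|\bc-a|$, both on $\mM$ and on the finitely many slices in Lemma \ref{lemm:trans}. By the previous paragraph, the level sets $\{|\bc-a|=\varrho\}\subset\mM$ are compact 1-manifolds, and only finitely many are nonempty. Hence
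\[N(a)=\#\{z\in\mM_t:|\bc(z)-a|=\varrho\}\bmod 2\]
is the same on all these slices. The part of $\mM_0$ on which $|\bc-a|\geq\varrho$ for all $a$ is a compact 1-manifold, so $\sum_aN(a)=0$. For $a\neq 0$, the part of $\mM_{t_a}$ on which $|\bc-a|\leq\varrho$ is compact by \eqref{eq:empty}, so $N(a)=0$. We reach a contradiction by showing that $N(0)=1$.

Take $a=0$ and $t=t_a$. Reducibles of class $0$ have $k=0$, so sequences converge to them without bubbling. Such a reducible consists of a solution $(B,\Psi)$ of \eqref{eq:sw} and a connection $B'$ with prescribed curvature. Modulo gauge, $B'$ ranges over a torus $H^1(S;\RR)/H^1(S;\ZZ)$. The conditions \eqref{eq:hol} read $\Hol_{\gamma_i}B'=-\Hol_{\gamma_i}B$, and cut out one point of this torus transversely. So there is an odd number of these reducibles.

At each of them, the stabiliser is the circle rotating $L'$. On the fixed part of a slice, the linearised equations are invertible, by the regularity just established. On the complementary part the circle acts with weight one. By \eqref{eq:index}, the equivariant Kuranishi model is therefore a map from a ball in $\CC^{n+1}$ to $\CC^n$, for some $n$, which commutes with multiplication by unit scalars. The points of $\mM_t$ on a generic small sphere in this model are the zeros of a transverse section of $\mathcal{O}(1)^{\oplus n}$ over $\CC\PP^n$, so their number is odd. Remove the interiors of these spheres from $\mM_t\cap\{|\bc|\leq\varrho\}$. What remains is a compact 1-manifold, and so $N(0)=1$.
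\end{proof}

\section{Basic notions}\label{sct:basics}

\subsection{Definitions}

Let $X$ be as in Theorem \ref{theo:main}. From now on $K^2$ means $K_X^2\geq 1$, and we may assume $\ell\geq 2$. Let $(\tX,\tilde\omega)$ be the rational blow-up of $X$ \cite[\S3.1]{ES}, in which $B_{p,q}$ is replaced by a neighbourhood of a chain of symplectic spheres $C_1,\ldots,C_\ell$ meeting orthogonally. Write $C=\sum C_j$. Then $b^+(\tX)=b^+(X)$, $\chi(\tX)=\chi(X)$, and
\[K_{\tX}^2=K^2-\ell,\qquad K_{\tX}\cdot C=\sum(b_j-2)=\ell+1.\]
Because $K_X=[\omega]$,
\begin{equation}\label{eq:span}
[\tilde\omega]-K_{\tX}\in\operatorname{span}_{\RR}(C_1,\ldots,C_\ell).
\end{equation}
The \emph{log discrepancies} $\alpha_j\in(0,1)$ are defined by requiring that
\[\kappa=K_{\tX}+\sum(1-\alpha_j)C_j\]
be orthogonal to every $C_j$.

\subsection{Combinatorics of Wahl chains}

Every Wahl chain is obtained from $[4]$ by the operations
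\[\mathsf{L}[b_1,\ldots,b_\ell]=[2,b_1,\ldots,b_\ell+1],\qquad\mathsf{R}[b_1,\ldots,b_\ell]=[b_1+1,\ldots,b_\ell,2].\]
For $[4]$ we have $p\alpha_1=1$. Each operation keeps the numbers $p\alpha_j$ of the old spheres, and gives the new sphere the sum of the numbers at the two old ends \cite[Proposition 2.1]{FRU}. So the $\alpha_j$ increase strictly in the order in which the spheres are created.

Group the operations, in the order applied, into maximal blocks of equal letters, of lengths $s_1,\ldots,s_r$. Thus $\ell=1+\sum s_i$. Reversing the chain if necessary, assume that the last block consists of $\mathsf{L}$'s, and put $s=s_r$. Let $D_i$ be the sphere whose entry is raised during the $i$th block. The following facts are read off from the operations.

\begin{lemm}\label{lemm:comb}
\leavevmode
\begin{enumerate}
\item $K_{\tX}\cdot D_1=s_1+2$, and $K_{\tX}\cdot D_i=s_i$ for $i>1$. We have $D_r=C_\ell$ and, if $r\geq 2$, $D_{r-1}=C_{s+1}$.
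\item The other spheres have square $-2$. They form $r$ \emph{runs} of consecutive spheres: the run $C_1,\ldots,C_s$ and, for each $i<r$, a possibly empty run $\mR_i$ of $s_i-1$ spheres joining $D_{i+1}$ to $D_{\max(i-1,1)}$.
\item The $\alpha_j$ increase strictly as one moves away from $D_1$. Moreover $\alpha_1=\alpha_2+\alpha_\ell$, and $\alpha_j>\alpha_\ell$ if and only if $j\leq s$.
\end{enumerate}
\end{lemm}

\subsection{The minimal model}

Suppose that $S$ is obtained from $\tX$ by successive symplectic blow-downs. Let $\mE\subset H^2(\tX)$ be the set of pullbacks of the classes blown down. These are orthogonal classes of square $-1$, and $K_{\tX}=K_S+\sum_{E\in\mE}E$. We identify $H^2(S)$ with $\mE^\perp$, and write $\bar x$ for the orthogonal projection of $x$ to $H^2(S)$. The class $[\omega_S]$ is the projection of $[\tilde\omega]$.

\begin{lemm}\label{lemm:model}
We can choose $S$ and a compatible $J$ so that $(S,J)$ is minimal and each $C_j$ is of one of two kinds.
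\begin{enumerate}
\item[(a)] $C_j$ is \emph{contracted}: $C_j=E_j-\sum_{E\in I_j}E$, where $E_j\in\mE$ and $I_j\subset\mE\setminus\{E_j\}$ has $b_j-1$ elements. Different $j$ give different $E_j$.
\item[(b)] $\bar C_j$ is the class of an immersed $J$-holomorphic sphere, and all the terms on the right of
\begin{equation}\label{eq:budget}
b_j-2=K_S\cdot C_j+\sum_{E\in\mE}E\cdot C_j
\end{equation}
are nonnegative.
\end{enumerate}
\end{lemm}
\begin{proof}
At each stage we keep a union of immersed symplectic spheres whose only singularities are positive orthogonal double points, starting with the chain. Choose a compatible $J$ which makes this union holomorphic. If there is no $J$-holomorphic $-1$-sphere, stop.

Otherwise add such a sphere $Z$ to the union, unless it is already a component. By \cite[Proposition 1.2]{McD} and \cite[Lemma 2.3]{Go}, a small isotopy makes all singularities positive orthogonal double points, and we may take the branches meeting $Z$ to be fibres of a standard neighbourhood of $Z$. Blow down $Z$. These branches become complex lines through the centre of a ball, and we perturb again to get double points. The process stops because $b^-$ decreases.

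A sphere which is never blown down satisfies (b). If the image of $C_j$ is blown down, then $C_j=E_j-\sum m_EE$, and the adjunction formula gives $\sum m_E(m_E-1)=0$. This is (a).
\end{proof}

By \eqref{eq:budget}, a $-2$-sphere of the chain which is not contracted is orthogonal to $K_S$ and to $\mE$. Its neighbours are then not contracted either. So a nonempty run is either entirely contracted, or it \emph{survives} as a chain of $J$-holomorphic $-2$-spheres in $S$.

\section{Towards a bound}\label{sct:towards}

For a class $x$, write $\bv(x)=\sum_j(x\cdot C_j)\be_j\in\ZZ^\ell$. The next lemma is a form of the basic observation of \cite{Ra,RU,ES}.

\begin{lemm}\label{lemm:one}
Every $E\in\mE$ has $E\cdot C\geq 1$. If equality holds, then $E=E_z$ for a contracted sphere $C_z$, and
\[\bv(E)=\be_x+\be_y-\be_z\quad\text{with}\quad\alpha_x+\alpha_y<\alpha_z,\]
for some $x,y$, which may be equal.
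\end{lemm}
\begin{proof}
By \eqref{eq:span}, $\kappa=[\tilde\omega]+\sum c_jC_j$. The $c_j$ are nonnegative, since the chain is negative definite and $\sum c_jC_j$ is negative on each $C_i$. Choose a compatible almost complex structure on $\tX$ which makes the chain holomorphic. Then $\kappa$ is positive on every irreducible curve other than the $C_j$. By the blow-up formula \cite{FS1} and Theorem \ref{theo:taubes}, $E$ is effective. It is not supported on the chain, as $K_{\tX}\cdot E<0$. Hence $\kappa\cdot E>0$, that is,
\[\sum_j(1-\alpha_j)\,E\cdot C_j>1.\]
So the positive entries of $\bv(E)$ add up to at least $2$. By Lemma \ref{lemm:model}, the only possible negative entry is a single $-1$, in position $z$ when $E=E_z$. Both claims follow.
\end{proof}

Call $E$ \emph{bad} if $E\cdot C=1$, and \emph{good} otherwise. Let $\delta$ be the number of bad classes, and define nonnegative integers
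\[e=\sum_{E\text{ good}}(E\cdot C-2),\qquad u=2K_S^2+K_S\cdot C.\]
We have
\begin{equation}\label{eq:count}
|\mE|=\ell-K^2+K_S^2,\qquad\sum_{E\in\mE}E\cdot C=\ell+1-K_S\cdot C.
\end{equation}
Subtracting, we see that there are at most $K^2+1$ good classes. Since the sum in \eqref{eq:count} equals $2|\mE|-\delta+e$, we also get
\begin{equation}\label{eq:length}
\ell=2K^2+1+\delta-u-e.
\end{equation}
The Noether inequality shows that $u$ is large when a long run survives.

\begin{prop}\label{prop:rank}
Suppose that $K^2\geq 2$, and that seven consecutive $-2$-spheres among $C_2,\ldots,C_{\ell-1}$ survive. Then:
\begin{enumerate}
\item $b^-(S)\leq 10u+19-K_S^2$, and $b^+\leq 2u+3$ if $\chi\geq 0$;
\item a negative definite subspace of $H^2(S;\RR)$ orthogonal to $K_S$ has dimension at most $10u+18$ if $u>0$, and at most $19$ if $u=0$.
\end{enumerate}
\end{prop}
\begin{proof}
Let $h=K_S+\bar C$. It is orthogonal to the seven spheres, and
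\[h^2\geq(K_{\tX}+C)^2=K^2-1>0.\]
Let $a\neq 0$ be special. By Lemma \ref{lemm:special}, the numbers $a\cdot K_S$ and $a\cdot\bar C_j$ are nonnegative. They are not all zero, by \eqref{eq:span}, because $a\cdot[\omega_S]>0$. So $a\cdot h>0$, and Corollary \ref{coro:bminus} gives (1).

This implies (2), except when $u>0$ and $K_S^2=0$. In that case $K_S\neq 0$. Adding $K_S$ to the subspace gives a negative semidefinite subspace of dimension one higher, and that dimension is at most $b^-(S)$.
\end{proof}

\section{Bounding bad curves}\label{sct:bounding}

\subsection{The shape of the bad classes}

The configuration in the next proposition is the long diagram of type II of Rana and Urz\'ua \cite[\S2]{RU}. We give a homological proof, valid in our setting.

\begin{prop}\label{prop:bad}
If $\delta\geq 1$, then $C_1$ is contracted. If $\delta\geq 2$, then $\delta=s$, the bad classes are $E_1,\ldots,E_s$, and there are a class $E_0\in\mE$ and an index $y$ with $s<y<\ell$ such that
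\begin{equation}\label{eq:long}
\bv(E_0)=\be_1+\be_y,\qquad\bv(E_j)=\be_{j+1}+\be_y-\be_j\quad(1\leq j\leq s).
\end{equation}
\end{prop}
\begin{proof}
Call an index $z$ bad if $C_z$ is contracted and $E_z$ is bad. We make two observations about a bad index $z$.

(i) \emph{If $1<z<\ell$, all members of $I_z$ are bad. If $z\in\{1,\ell\}$, all but one are. A bad $E_{z'}\in I_z$ has $\alpha_{z'}>\alpha_z$.} Indeed, pairing the formula for $C_z$ with $C$ shows that $\sum_{E\in I_z}(E\cdot C-1)$ is $0$ in the first case and $1$ in the second. The last claim is Lemma \ref{lemm:one}, since $E_{z'}\cdot C_z=1$.

(ii) \emph{If $1<z<\ell$, and $z'=z\pm1$ has $\alpha_{z'}>\alpha_z$, then $z'$ is bad and $E_{z'}\in I_z$.} Indeed, $E_z\cdot C_{z'}=0$ by Lemma \ref{lemm:one}, while $C_z\cdot C_{z'}=1$. So some member of $I_z$ is negative on $C_{z'}$.

The index of $D_1$ is not bad, as it minimises $\alpha$. We claim that $\ell$ is not bad either. If it were, then $r\geq 2$ and $b_\ell=s+2$. By (i) and Lemma \ref{lemm:comb}(3), the $s$ bad members of $I_\ell$ would be $E_1,\ldots,E_s$. Then $\bv(E_1)=\be_\ell+\be_x-\be_1$ with $\alpha_x<\alpha_1-\alpha_\ell=\alpha_2$, so $E_1\cdot C_2=0$. If $s\geq 2$, this contradicts (ii) for $z=2$. If $s=1$, then $\alpha_x<\alpha_2$ shows that $C_2=D_{r-1}$ is not $D_1$, so $\ell\geq 4$. Write $C_1=E_1-E'$. Then $E'\cdot C_2=-1$ and $E'\cdot C_\ell=1$, so $I_\ell=\{E_1,E'\}$. This gives
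\[E_\ell\cdot C_2=(C_\ell+E_1+E')\cdot C_2=-1,\]
which is impossible. The claim follows.

By (ii), the bad indices are now $1,\ldots,\delta$, and they all lie to the left of $D_1$. Suppose that $\delta\geq 2$. By (ii), $\bv(E_1)=\be_2+\be_y-\be_1$ with $\alpha_y<\alpha_1-\alpha_2=\alpha_\ell$, so $s<y<\ell$. Define $E_0$ by $C_1=E_1-E_0$. For $2\leq j\leq s$ we find inductively that $E_{j-1}\cdot C_j=1$, which forces the $-2$-sphere $C_j$ to be contracted, with $C_j=E_j-E_{j-1}$. This proves \eqref{eq:long}, and so $\delta\geq s$.

Suppose that $s+1$ were bad. Since $b_{s+1}\geq 3$, (i) would put two of $E_1,\ldots,E_s$ in $I_{s+1}$. By \eqref{eq:long} this requires $y=s+1$. But then $E_s\cdot C_{s+1}=2$, which is impossible for a contracted sphere.
\end{proof}

\subsection{The second run}

In this subsection we assume that $\delta=s\geq 3$. Put $\Gamma=C_y$. By \eqref{eq:long} and Lemma \ref{lemm:model}:
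\begin{itemize}
\item if $\Gamma$ is contracted, then $y\neq s+1$ and $K_{\tX}\cdot\Gamma\geq s$;
\item if not, then $K_{\tX}\cdot\Gamma\geq s+1$, with strict inequality if $y=s+1$.
\end{itemize}
Hence $\Gamma=D_i$ for some $i<r$, and $s_i\geq s-2$. We follow the run $\mR_i$.

\begin{lemm}\label{lemm:dies}
If $\mR_i$ is empty or contracted, then $\ell\leq 3K^2+3$. If moreover $K^2=1$, then $\ell\leq 5$.
\end{lemm}
\begin{proof}
If $\mR_i$ is nonempty, its spheres are $s_i-1$ linearly independent differences of members of $\mE$, so they involve at least $s_i$ members. By \eqref{eq:long}, none of these is among $E_0,\ldots,E_s$. Together with $E_0$, this gives $s_i+1$ good classes, so $s_i\leq K^2$. The same holds if $\mR_i$ is empty, as then $s_i=1$. Thus $s\leq K^2+2$, and \eqref{eq:length} gives $\ell\leq 3K^2+3$.

If $K^2=1$ and $\ell=6$, then $s=3$, $i=1$, $s_1=1$ and $\Gamma$ is contracted. The chain is $[2,2,2,3,5,5]$, and $\Gamma=C_5=E_5-E_0-E_1-E_2-E_3$. Then $E_5\cdot C_4=2$. As $b_4=3$, neither case of Lemma \ref{lemm:model} allows this.
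\end{proof}

Define
\[\nu=\ell-2s-1=s_1+\cdots+s_{r-1}-s.\]

\begin{lemm}\label{lemm:survives}
Suppose that $\mR_i$ is nonempty and survives. Then $\nu\geq 0$, and $S$ contains a chain of $s-1$ holomorphic $-2$-spheres. If $\nu\leq 1$, then $i=1$ and $s_1\geq s-1$.
\end{lemm}
\begin{proof}
If $1<i=r-1$, then $y=s+1$, so $s_i\geq s+2$. If $1<i<r-1$, then $s_i\geq s$, and $s_1,s_{r-1}\geq 1$. In both cases $\nu\geq 2$, and $\mR_i$ has at least $s-1$ spheres.

If $i=1$, then $\Gamma$ meets $\mR_1$, so it is not contracted, and $s_1\geq s-1$. We are done if $s_1\geq s$. If $s_1=s-1$, then $y\neq s+1$, so $r\geq 3$ and $\nu\geq 0$. In this case $E_0,\ldots,E_s$ account for the whole of \eqref{eq:budget} for $\Gamma$. Therefore
\begin{equation}\label{eq:gammabar}
\bar\Gamma=\Gamma+E_0+\cdots+E_s
\end{equation}
is a $-2$-sphere in $S$, and it extends $\mR_1$ to a chain of length $s-1$.
\end{proof}

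\subsection{The bound}

\begin{theo}
We have $\ell\leq 4K^2+1$, and $\ell\leq 4K^2+1-2u_0$ if $K^2\neq 10$.
\end{theo}
\begin{proof}
Note that $2u_0\leq K^2-2$ when $K^2\geq 2$. So the theorem follows from \eqref{eq:length} if $\delta\leq 2$, and it holds in the situation of Lemma \ref{lemm:dies}. In the remaining case Lemma \ref{lemm:survives} applies, and \eqref{eq:length} becomes
\[s=2K^2-u-e-\nu,\qquad\ell=4K^2+1-(2u+2e+\nu).\]
Thus $\ell\leq 4K^2+1$. This finishes the proof for $K^2\leq 10$, since $u_0=0$ for $K^2\leq 9$.

Let $K^2\geq 11$, and suppose for a contradiction that $2u+2e+\nu<2u_0$. Then $s>2K^2-2u_0\geq 13$, so $\mR_i$ is long enough for Proposition \ref{prop:rank}. By Lemma \ref{lemm:survives}, $s\leq 10u+19$ if $u>0$, and $s\leq 20$ if $u=0$. The definition of $u_0$ gives $2K^2\geq 11u_0+9$, so
\[11(u_0-u)-11\leq 2K^2-u-s=e+\nu<2(u_0-u).\]
Hence $u=u_0-1$, and so $e=0$ and $\nu\leq 1$. If $u=0$, then $2K^2=s+\nu\leq 21$, which is false. So $u>0$, and
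\[10u+19\geq s=2K^2-u-\nu\geq 10u+20-\nu.\]
We conclude that $\nu=1$, $s=10u+19$ and $2K^2=11u+20$. In particular $u$ is even, so $s\geq 39$.

By Proposition \ref{prop:rank}(2), $S$ contains no chain of $s$ holomorphic $-2$-spheres. By Lemma \ref{lemm:survives}, $i=1$ and there are four possibilities for $(s_1,\ldots,s_{r-1})$. In each, $D_2$ meets $\mR_1$ and so is not contracted.

\emph{Case $(s+1)$.} The run $\mR_1$ is a chain of length $s$.

\emph{Case $(s,1)$.} Here $D_2=C_{s+1}$ has square $-3$ and meets $E_s$. So $\bar D_2$ is a $-2$-sphere, which extends $\mR_1$ to a chain of length $s$.

\emph{Case $(s-1,2)$.} The run $\mR_2$ is a single sphere meeting $\Gamma$. The only members of $\mE$ which meet $\Gamma$ are $E_0,\ldots,E_s$, and these are orthogonal to $\mR_2$. So $\mR_2$ survives. By \eqref{eq:gammabar}, $\mR_1,\bar\Gamma,\mR_2$ is a chain of length $s$.

\emph{Case $(s-1,1,1)$.} Here $D_2$ has square $-3$ and is orthogonal to $E_0,\ldots,E_s$. So $\bar\Gamma,\mR_1,\bar D_2$ is a chain of length $s$, and $\bar D_2$ cannot be a $-2$-sphere. By \eqref{eq:budget}, $\bar D_2=D_2$ and $K_S\cdot D_2=1$. The chain is negative definite, so Proposition \ref{prop:rank}(1) gives $K_S^2=0$ and $b^-(S)=s$.

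Let $a\neq 0$ be special. By Lemma \ref{lemm:special}, $a^2=a\cdot K_S=0$, and $a$ is orthogonal to $\bar\Gamma$ and $\mR_1$. So $a$, $K_S$ and these $s-1$ spheres span a negative semidefinite space. Its dimension is at most $s$, so $a$ is a multiple of $K_S$, and the multiple is positive because both classes are effective. Now apply Corollary \ref{coro:bminus} to $h=D_2+2K_S$, which has $h^2=K_S\cdot h=1$, and to seven spheres of $\mR_1$ which miss $D_2$. We get $s=b^-(S)\leq 29$.

Every case is contradictory, and the theorem follows.
\end{proof}

\section{Special case}\label{sct:special}

\begin{theo}\label{theo:special}
If $q=1$, then \eqref{eq:mainspecial} holds. If in addition $K^2=\chi=5$ and $b^+=9$, then $\ell\leq 8$.
\end{theo}
\begin{proof}
The chain is $[2,\ldots,2,\ell+3]$, with $s=\ell-1$, and we may assume $\ell\geq 3$. No index lies strictly between $s$ and $\ell$, so $\delta\leq 1$ by Proposition \ref{prop:bad}. If the run $C_1,\ldots,C_{\ell-1}$ were contracted, then $|\mE|\geq\ell$, and \eqref{eq:count} would give $\ell+1\geq 2\ell-1$. So the run survives and $\delta=0$. By \eqref{eq:length},
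\begin{equation}\label{eq:q1}
\ell\leq 2K^2+1-u.
\end{equation}
This proves \eqref{eq:mainspecial} for $K^2\leq 9$. For $K^2\geq 10$, the right side of \eqref{eq:mainspecial} is at least $20$, so assume $\ell\geq 21$. Proposition \ref{prop:rank}(2) then gives $u>0$ and $\ell\leq 10u+19$. Adding ten times \eqref{eq:q1} gives $11\ell\leq 20K^2+29$.

For the last claim, suppose that $\ell\geq 9$. Proposition \ref{prop:rank}(1) applies to $C_2,\ldots,C_8$ and gives $u\geq 3$. Then \eqref{eq:q1} gives $\ell\leq 8$, a contradiction.
\end{proof}

This completes the proof of Theorem \ref{theo:main} and of the bound in Corollary \ref{coro:quintic}.

\section{Examples}\label{sct:examples}

Our examples are rational blow-downs \cite{FS2,Sy} of blown-up elliptic surfaces. The first lemma is known: the case $d=10n-1$ is due to Stothers and Shioda \cite{St,Sh}, and the splitting of fibres is as in \cite{MP}.

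\begin{lemm}\label{lemm:elliptic}
For $n\geq 2$ and $2\leq d\leq 10n-1$, there is an elliptic surface over $\CC\PP^1$ with $\chi=n$ and a section, which has one fibre of type $I_d$ and all other singular fibres of type $I_1$.
\end{lemm}
\begin{proof}
Take a plane trivalent tree with $2n+1$ leaves, and attach a loop at each leaf. The resulting trivalent graph has $12n$ half-edges, and its faces are $2n+1$ monogons and one $(10n-1)$-gon. It defines three permutations with product $1$, which generate a transitive group and have cycle types $(3^{4n})$, $(2^{6n})$ and $(10n-1,1^{2n+1})$. Factor the last into a $d$-cycle and $10n-1-d$ transpositions.

Riemann's existence theorem gives a rational function of degree $12n$ whose zeros are triple, whose $1$-points are double, and whose poles are simple except for one of order $d$. It has the form $f^3/(f^3-g^2)$, for coprime forms $f,g$ of degrees $4n,6n$. Take the minimal resolution of $y^2=x^3-3fx+2g$.
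\end{proof}

Write $\sigma$ for the section and $F$ for the class of a fibre. Smoothing a section with nodal fibres is a familiar device \cite{SS}. Our surfaces have too few nodal fibres, so we use one of them $k$ times, by adapting the braided tori of \cite{FS3}.

\begin{lemm}\label{lemm:sphere}
Fix a K\"ahler form, a fibre $F_0$ of type $I_1$, and $k\geq 1$. The class $\sigma+kF$ is represented by an immersed symplectic sphere $\Sigma$ whose only singularities are $k$ transverse double points. It is holomorphic near these points, and it agrees with $\sigma$ outside a small neighbourhood of $F_0$.
\end{lemm}
\begin{proof}
In a ball $U$ about the node of $F_0$, write the fibration as $z=xy$. Outside $U$, identify a neighbourhood of $F_0$ smoothly with the product of $S^1\times[0,1]$ and a disc with coordinate $z$. Choose a smooth function $\varphi\colon[0,1]\to[0,1]$ with $\varphi(0)=0$ and $\varphi(1)=1$, constant near the endpoints and near the position of $\sigma\cap F_0$. For $j\in\ZZ/k$, put
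\[z_j(t)=\epsilon\bigl(\exp(2\pi i(j+\varphi(t))/k)-1\bigr).\]
Outside $U$, take the $k$ disjoint cylinders $z=z_j(t)$. Inside $U$, take the $k$ disjoint curves $xy=z_j(0)$. These pieces join up cyclically, and exactly one of them, $xy=0$, is singular. So they form an immersed sphere in the class $kF$ with one double point. It is symplectic for small $\epsilon$. It meets $\sigma$ transversely in $k$ points, near which it is holomorphic. Smooth one of these $k$ points symplectically.
\end{proof}

\begin{prop}\label{prop:examples}
Let $n\geq 2$ and $k\geq 1$. In each of the following cases there is a simply connected symplectic manifold with $K=[\omega]$ and $b^+=2n-1$ which has the stated $K^2$ and contains the stated ball.
\begin{enumerate}
\item[(a)] If $s=n-2+2k\leq 10n-1$: $K^2=n-2+k$, and a ball of length $\ell=2s+1$.
\item[(b)] If $\ell=n-3+2k\leq 10n-1$ and $n+k\geq 4$: $K^2=n-3+k$, and $B_{\ell+1,1}$.
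\end{enumerate}
\end{prop}
\begin{proof}
We first construct a projective surface $Y$. In case (a), use Lemma \ref{lemm:elliptic} with $d=s$, and let $\Gamma$ be the component of the $I_s$ fibre which meets $\sigma$. Blow up a node of this fibre lying on $\Gamma$. Then blow up $s$ more times, each time at the point where $\Gamma$ meets the newest exceptional curve. The fibre now consists of a $-1$-curve $\Theta$ and a chain $C_1,\ldots,C_{\ell-1}=\Gamma$ of type
\[[\underbrace{2,\ldots,2}_{s},3,\underbrace{2,\ldots,2}_{s-2},s+3].\]
In case (b), take $d=\ell$ and do not blow up. Label the components of the $I_\ell$ fibre cyclically as $C_1,\ldots,C_{\ell-1},\Theta$, so that $\sigma$ meets $C_{\ell-1}$.

Next we choose a K\"ahler class. For a small rational $\epsilon>0$, define
\[H=K_Y+\tfrac12(\sigma+kF)+\sum_{j<\ell}x_jC_j\]
by requiring $H\cdot C_j=\epsilon$ for all $j<\ell$. The chain is connected and negative definite, and $K_Y+\frac12\sigma$ is nonnegative on its spheres and positive on $C_{\ell-1}$. So all $x_j>0$. Since $H\cdot F=\frac12$, we have $H\cdot\Theta>0$. Also
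\[H\cdot\sigma=\tfrac12(n+k)-2+x_{\ell-1}>0.\]
In case (b) this is clear. In case (a), the equation $H\cdot\Gamma=\epsilon$ gives $x_{\ell-1}>(s+1)/(s+3)>\frac12$. Now $H$ is effective and contains a positive multiple of $F$, and its only horizontal component is $\sigma$. Hence it is positive on every curve, and it is ample by the Nakai--Moishezon criterion.

Take a K\"ahler form $\omega_0$ in the class $H$, and a sphere $\Sigma$ from Lemma \ref{lemm:sphere}. Let $\pi\colon\tX\to Y$ be the blow-up at the $k$ double points of $\Sigma$, and let $C_\ell$ be the proper transform of $\Sigma$. Then $C_\ell^2=-n-2k$, which is $-(s+2)$ in case (a) and $-(\ell+3)$ in case (b). So $C_1,\ldots,C_\ell$ is a Wahl chain, with blocks $(s-1,1,s)$ in case (a) and $(\ell-1)$ in case (b). Moreover
\[\pi^*H=K_{\tX}+\tfrac12C_\ell+\sum_{j<\ell}x_jC_j.\]
Let $\vartheta$ be a closed real $(1,1)$-form in the class $C_\ell$ which is positive along the exceptional curves of $\pi$. For small $\epsilon'>0$, the form $\tilde\omega=\pi^*\omega_0+\epsilon'\vartheta$ is K\"ahler, makes the whole chain symplectic, and satisfies \eqref{eq:span}.

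Make the intersections orthogonal, and rationally blow down the chain symplectically \cite{Sy}. Call the result $(X,\omega)$. By \eqref{eq:span}, $[\omega]$ and $K_X$ agree on the complement of the rational homology ball, so they agree in $H^2(X;\RR)$. We have $K_X^2=K_{\tX}^2+\ell$. This is $s-k$ in case (a) and $\ell-k$ in case (b), as claimed.

Finally, $\tX$ is simply connected, and the meridian of $C_\ell$ generates the fundamental group of the link of the chain. A second $I_1$ fibre meets the chain once, in $C_\ell$, so this meridian is null-homotopic in the complement. The fundamental group of the link surjects onto that of $B_{p,q}$, so $X$ is simply connected.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:sharp} and Corollary \ref{coro:quintic}]
Fix $K^2\geq 1$. In (a), take $n=u_0+2$ and $k=K^2-u_0$. Then $s=2K^2-u_0\leq 10u_0+19=10n-1$, and $\ell=4K^2+1-2u_0$.

In (b), put $u_1=\max(0,\lceil(2K^2-18)/11\rceil)$, and take $n=u_1+2$ and $k=K^2+1-u_1$. Then $\ell=2K^2+1-u_1\leq 10n-1$, and this is the right side of \eqref{eq:mainspecial}.

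Case (b) with $n=5$ and $k=3$ gives $B_{9,1}$ in a simply connected manifold with $K^2=5$ and $b^+=9$. Its intersection form is odd, so it is homeomorphic to the quintic by Freedman's theorem.
\end{proof}

\end{document}
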